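# The Euler equations as the limit of the motion of many rigid bodies in an irrotational fluid, at positive volume fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A small rigid body surrounded by a circulation in a planar perfect fluid moves like a point vortex, and many point vortices approximate the Euler equations. We prove that these two limits can be taken together, and that the solid phase need not become dilute. We consider $N$ bodies of arbitrary smooth shapes, with the density of the fluid, moving freely in an irrotational flow. Their circulations are of order $\pm1/N$ and their diameters may be a small fixed multiple of $N^{-1/2}$. Given a Lipschitz Euler flow on any bounded time interval, if the bodies are initially separated and well distributed, then they do not collide, the velocity converges in $L^2$ at the optimal rate $N^{-1/2}$, and every body follows a trajectory of the limit flow. No lattice structure is assumed.

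The proof first reduces the bodies to point vortices with small velocity defects, uniformly in $N$. We then show that such vortices keep mutual distances of order $N^{-1/2}$. This rests on a modulated energy localized at the microscopic scale, with a weight which is made constant on tight clusters of vortices by a convex minimization problem.

## 1 Introduction

Point vortices have been regarded as the elementary particles of planar hydrodynamics since Helmholtz and Kirchhoff, and two families of theorems support this view. The first derives the motion of finitely many vortices from a finer model, such as concentrated solutions of the Euler [18] or Navier–Stokes [6] equations. Glass, Munnier and Sueur [10] showed that the fluid in the finer model may be irrotational: a rigid body surrounded by a circulation moves like a point vortex when its radius and mass tend to zero. Fluids with vorticity were treated in [8, 9], and a fixed number of bodies in [11]. The second family recovers the Euler equations from $N$ point vortices as $N\to+\infty$. We refer to [12] for vortices starting on a grid, to [24] for a compactness approach, and to [4, 25, 22] for the modulated energy method.

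Together these results suggest that an irrotational fluid carrying many small solids should obey, on large scales, the Euler equations with vorticity. However they only give an iterated limit, in which the radii are first sent to zero at fixed $N$. The mean-field derivations of gyroscopic spray models [20, 19] also start from point particles.

The goal of this paper is to prove the joint limit, up to the largest possible order of size. The solids may have diameters proportional to their mean spacing, so that they fill a volume which stays positive as $N\to+\infty$; see Theorem 2.2. By Proposition 2.3, every Euler flow with smooth compactly supported vorticity, of arbitrary sign, is obtained in this way.

The main obstacle is that a perfect fluid does not prevent contacts [15], and the model stops at the first one. Every pair of solids must therefore be kept at a distance of order $N^{-1/2}$ during a time of order one. The usual modulated energy cannot do this: being a sum of $N$ comparable contributions, it tolerates one pair at distance $e^{-N}$. Minimal distances were propagated by Hauray [13] for kernels less singular than the Biot–Savart kernel, and in [12] thanks to the grid. The closest result is the recent work of Nguyen and Serfaty [21]. For general planar kernels of Coulomb strength and smooth limit densities, they control the empirical measure down to the scale $N^{-1/2}$ on arbitrary time intervals, for weak solutions which may undergo collisions. For Coulomb kernels in dimension at least three they bound the minimal distance from below for a short time.

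In a first step we describe each solid by its impulses. Its center of vorticity then solves the point vortex system up to a small defect. Its fast gyration is controlled by an energy, in the spirit of the modulated energy of [10], which only requires a bound on the strain created by the other solids.

In a second step we prove that point vortices with small defects stay separated and create a bounded strain; see Theorem 2.4. We localize the modulated energy around each point of the plane, on a large but fixed number of interparticle distances. Local energies go back to Fritz and Dobrushin [5] for infinite particle systems, and are central for Coulomb gases at equilibrium [1]; see [23] for localized commutator estimates. Here the flux of energy is cubic, and it is unbounded inside a tight cluster of vortices. We remove this singularity by choosing a weight which is exactly constant on clusters. Since the clusters change with time, we select them through the minimization problem known in statistics as convex clustering [14]. Its optimality conditions give a counting bound in the manner of Cartan's lemma, and they allow the fast internal motions to be cancelled by the symmetrization of Delort and Schochet [3, 24].

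## 2 Main results

### 2.1 Dynamics of $N$ solids with circulation

We write $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$, we denote by $R(\theta)$ the rotation of angle $\theta$, and we set
$$G(x)=-\frac1{2\pi}\ln|x|,\qquad K=-\nabla^\perp G=\frac{x^\perp}{2\pi|x|^2}.$$
We fix a radial probability density $\varrho\in C_c^\infty(B(0,1))$ and let $\varrho_r=r^{-2}\varrho(\cdot/r)$. We also fix an arbitrary finite family $\mathfrak S$ of shapes, that is, of smooth compact simply connected domains, contained in the closed unit disc and with centroid $0$.

The solids are
$$\mathcal S_i(t)=h_i(t)+\varepsilon_iR(\theta_i(t))\Sigma_i,\qquad \Sigma_i\in\mathfrak S,\quad 1\le i\le N,$$
and the fluid fills their complement $\mathcal F(t)$ in $\mathbb R^2$. Fluid and solids have density $1$, so the masses are $|\mathcal S_i|$ and the moments of inertia are $\mathcal J_i=\int_{\mathcal S_i}|x-h_i|^2dx$. With $n$ the unit normal pointing out of the fluid, the system reads
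$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\Pi=0,\qquad \operatorname{div}u=\operatorname{curl}u=0\quad\text{in }\mathcal F(t),\\
&u\cdot n=\big(h_i'+\theta_i'(x-h_i)^\perp\big)\cdot n\ \text{ on }\partial\mathcal S_i(t),\qquad u\to0\ \text{ at infinity},\\
&|\mathcal S_i|\,h_i''=\int_{\partial\mathcal S_i}\Pi n\,ds,\qquad \mathcal J_i\theta_i''=\int_{\partial\mathcal S_i}\Pi\,(x-h_i)^\perp\cdot n\,ds.
\end{aligned}\tag{2.1}
$$
The counterclockwise circulations $\gamma_i$ around the solids are constant. It is classical that (2.1) reduces to a second-order ODE for $(h_i,\theta_i)_i$, whose coefficients are smooth as long as the solids are disjoint; see [17, Chapter VI] and [10, 7]. Thus there is a unique maximal solution, which can be continued as long as the velocities of the solids stay bounded and their mutual distances stay bounded from below.

*Vorticity of a solid.* We extend $u$ inside each solid by its rigid velocity. Then $u=\sum_iK*\mu_i$, where the measure $\mu_i$ is the sum of $2\theta_i'\,dx$ on $\mathcal S_i$ and of the tangential jump of $u$ on $\partial\mathcal S_i$. Its mass is $\gamma_i$. We denote its total variation by $\|\mu_i\|$.

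### 2.2 The limit of many solids

We call *$(M,T)$-flow* a field $U=K*\omega$, where $\omega$ is bounded and compactly supported in $[0,T]\times\mathbb R^2$, such that
$$\partial_t\omega+\operatorname{div}(\omega U)=0,\qquad \|\nabla U\|_{L^\infty}\le M .$$
Such a field is bounded and Lipschitz in $(t,x)$. We denote its flow map by $\Phi_t$. A compactly supported Hölder continuous vorticity, or a smooth patch, generates an $(M,T)$-flow for every $T$, with $M$ depending on $T$; see [2].

The small parameter is the spacing $\ell\in(0,1]$, which should be thought of as $N^{-1/2}$.

**Definition 2.1.** Let $A,D\ge1$. Initial data for (2.1) are *$(A,D)$-admissible at scale $\ell$* if $\gamma_i=\pm\ell^2$ for all $i$, $N\le A\ell^{-2}$, and at $t=0$:

1. $|h_i-h_j|\ge\ell/A$ for $i\ne j$, and $|h_i-h_j|\ge D\ell$ if $\gamma_i\ne\gamma_j$;
2. $\|\mu_i\|\le A\ell^2$ for all $i$;
3. $\|\varrho_\ell*u-U\|_{L^2}+\|\varrho_\ell*u-U\|_{BMO}\le A\ell$.

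Our main result is the following.

**Theorem 2.2.** *Let $A\ge1$ and $M,T>0$. There exist $\eta,c,C,D>0$, depending only on $A,M,T$ and $\mathfrak S$, with the following property. Let $U$ be an $(M,T)$-flow and $\ell\in(0,1]$. Consider data which are $(A,D)$-admissible at scale $\ell$, with*
$$0<\varepsilon_i\le\eta\ell\quad\text{for all }i .$$
*Then the solution of (2.1) exists on $[0,T]$, and for all $t\in[0,T]$,*
$$\operatorname{dist}(\mathcal S_i(t),\mathcal S_j(t))\ge c\ell\quad\text{for all }i\ne j,\tag{2.2}$$
$$\|u(t)-U(t)\|_{L^2(\mathbb R^2)}^2\le C\ell^2+C\ell^4\sum_i\ln(\ell/\varepsilon_i),\tag{2.3}$$
$$\max_i|h_i(t)-\Phi_t(h_i(0))|\le C\ell\,e^{C\sqrt{|\ln\ell|}} .\tag{2.4}$$

Theorem 2.2 is proved in Section 5. Its hypotheses can be met for a large class of flows.

**Proposition 2.3.** *Let $\omega(0)$ be compactly supported. Assume that it is either Lipschitz, or bounded and of one sign with $U(0)$ Lipschitz. There exist $A,\eta_0>0$ such that the following holds for every $D$ and every small enough $\ell$ with $\int\omega(0)\in\ell^2\mathbb Z$. One can find positions and circulations, with $N\ell^2=\|\omega(0)\|_{L^1}+O(\ell^2)$, such that for any shapes in $\mathfrak S$, any orientations and any sizes $\varepsilon_i\le\eta_0\ell$, there are initial velocities for which the data are $(A,D)$-admissible at scale $\ell$.*

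The proof is given in Section 9. Take $\omega(0)\ne0$ and $\varepsilon_i=\min(\eta,\eta_0)\ell$. Then the total area of the solids is bounded from below independently of $N$, while $\|u-U\|_{L^2}=O(N^{-1/2})$ on $[0,T]$.

### 2.3 Separation of point vortices with defects

The rescaling
$$x\mapsto x/\ell,\qquad u\mapsto u/\ell,\qquad t\mapsto t\tag{2.5}$$
preserves (2.1) and the class of $(M,T)$-flows. It turns the circulations into signs $\sigma_i=\pm1$. The key to Theorem 2.2 is the next statement, written in these units.

**Theorem 2.4.** *Let $A\ge1$ and $M,T>0$. There exist $\delta\in(0,\frac1{2A})$ and a radial probability density $\bar\varrho\in C_c^\infty(\mathbb R^2)$, depending only on $A,M,T$, with the following property. Let $U$ be an $(M,T)$-flow and $T'\le T$. Let $X_1,\dots,X_N\in C^1([0,T'];\mathbb R^2)$ be distinct at each time and satisfy*
$$X_i'=\sum_{j\ne i}\sigma_jK(X_i-X_j)+e_i,\qquad |e_i|\le\delta .\tag{2.6}$$
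*Assume that at $t=0$ one has $|X_i-X_j|\ge1/A$ for $i\neq j$, $|X_i-X_j|\ge\delta^{-2}$ if $\sigma_i\ne\sigma_j$, and*
$$\Big\|\sum_j\sigma_j(K*\varrho)(\cdot-X_j)-U\Big\|_{BMO}\le A .\tag{2.7}$$
*Then on $[0,T']$:*

*(a) $|X_i-X_j|\ge2\delta$ for $i\ne j$;*

*(b) $\big|\sum_{j\ne i}\sigma_j\nabla K(x-X_j)\big|\le\delta^{-3}$ for $|x-X_i|\le\delta/2$;*

*(c) the field $\bar u=\sum_j\sigma_j(K*\bar\varrho)(\cdot-X_j)$ satisfies $\|\nabla\bar u\|_{L^\infty}\le M+1$ and $|X_i'-\bar u(X_i)|\le\delta^{-2}$.*

Theorem 2.4 is proved in Section 6. For $e_i=0$ it shows that the point vortex system preserves separation at the scale $N^{-1/2}$ on any bounded time interval.

## 3 Comments and organization of the paper

### 3.1 Comments

The order of size in Theorem 2.2 is optimal, since the solids have to fit in the space available. When $\varepsilon_i$ is comparable to $\ell$ and $\omega$ is continuous and nonzero, the rate in (2.3) is optimal too. Indeed a fixed proportion of the plane is covered by disjoint fluid discs of radius comparable to $\ell$, on which $\operatorname{curl}(u-U)=-\omega$.

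The solids need not be launched with the velocity of the fluid. Condition 2 allows relative velocities of order $\ell^2/\varepsilon_i$, hence fast gyrations of the kind met in [10].

The equality of the densities is used in Lemma 4.1, and we prove nothing without it. At positive volume fraction, different densities make the mixture inhomogeneous, and one no longer expects the same limit. The constant $\eta$ is very small and depends on $T$. Bounded containers are not treated, nor are independently sampled positions, which violate condition 1.

### 3.2 Organization of the paper

Section 4 studies one solid in the flow created by the others. Section 5 deduces Theorem 2.2 from Theorem 2.4. The latter is proved in Section 6, assuming two propositions: the construction of a weight, done in Section 7, and a local energy estimate, done in Section 8. Section 9 constructs admissible data. In Sections 4 to 8 we use the units (2.5).

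## 4 Case of a solid in a bounded strain

The *center of vorticity* $X_i$ of the $i$-th solid, and the field $u_i^e$ created by the other solids, are defined by
$$\sigma_iX_i=\langle\mu_i,x\rangle,\qquad u_i^e=\sum_{j\ne i}K*\mu_j .$$

### 4.1 Evolution of the impulses

**Lemma 4.1.** *For $\varphi(x)=x_1$, $x_2$ or $|x|^2$, one has $\frac d{dt}\langle\mu_i,\varphi\rangle=\langle\mu_i,u_i^e\cdot\nabla\varphi\rangle$.*

*Proof.* We argue near a fixed time. Let $\tilde\varphi\in C_c^\infty$ be equal to $\varphi$ near $\mathcal S_i$ and to $0$ near the other solids. The field $V=\nabla^\perp\tilde\varphi$ is divergence free, and rigid near each solid. We test the fluid equation and Newton's laws with $V$. The pressure terms cancel and, since the density is $1$ everywhere,
$$-\frac d{dt}\langle\mu_i,\varphi\rangle=\frac d{dt}\int_{\mathbb R^2}u\cdot V=\int_{\mathbb R^2}u\otimes u:\nabla V .$$
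The last integrand vanishes near the solids, where $\nabla V$ is skew-symmetric. Elsewhere $u$ is harmonic, so we may replace it by $\varrho_r*u$ with $r$ small. With $\mu_i^r=\varrho_r*\mu_i$, an integration by parts turns the right-hand side into
$$-\int\mu_i^r\,(K*\mu_i^r+u_i^e)\cdot\nabla\varphi .$$
The term containing $K*\mu_i^r$ vanishes after symmetrization, because $K$ is odd and $\nabla\varphi(x)-\nabla\varphi(x')$ is parallel to $x-x'$. It remains to let $r\to0$. ∎

### 4.2 Modulated energy estimate

**Proposition 4.2.** *There is $C_0\ge1$, depending only on $\mathfrak S$, with the following property. Assume that on $[0,T']$ the disc $B(h_i,2\varepsilon_i)$ meets no other solid, that $|\nabla u_i^e|\le M'$ in this disc, and that $\varepsilon_i^2M'\le1$. Then on $[0,T']$,*
$$\|\mu_i(t)\|\le C_0\|\mu_i(0)\|e^{C_0M't},\tag{4.1}$$
$$\varepsilon_i|h_i'-u_i^e(h_i)|+\varepsilon_i^2|\theta_i'|+\sup_x\,(\varepsilon_i+|x-h_i|)\,|K*\mu_i(x)|\le C_0\|\mu_i\| .\tag{4.2}$$

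*Proof.* We drop the index $i$. Let $\nu$ be the image of $\mu$ under $x\mapsto Y=R(-\theta)(x-h)/\varepsilon$. It is a measure on $\Sigma$ with $\|\nu\|=\|\mu\|\ge1$.

For $F\in C^3(\Sigma)$, let $\tilde F$ be the continuous extension of $F$ which is bounded and harmonic outside $\Sigma$, and let $\nu[F]=\Delta\tilde F$. This measure has zero mass. By Schauder estimates and Green's formula,
$$\|\nu[F]\|+\|\nabla\tilde F\|_{L^\infty}\le C\|F\|_{C^3},\qquad \langle\nu[F],F\rangle=-\int_{\mathbb R^2}|\nabla\tilde F|^2 .$$
Let $\nu_0$ be the equilibrium probability measure of $\Sigma$, whose potential is constant on $\Sigma$.

Near the solid write $u^e=\nabla^\perp\psi^e$. Let $r(Y)$ be the difference between $\psi^e$ and its first-order Taylor polynomial at $h$. Since $\psi^e$ is harmonic, $\|r\|_{C^3(\Sigma)}\le C\varepsilon^2M'$. We introduce the modulated velocity $p=(p_1,p_2)\in\mathbb R^2\times\mathbb R$ and the polynomial $P_p$ by
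$$p_1=-\varepsilon R(-\theta)(h'-u^e(h))^\perp,\qquad p_2=\varepsilon^2\theta',\qquad P_p(Y)=p_1\cdot Y+\tfrac12p_2|Y|^2 .$$
As $u$ is rigid in the solid, $-G*\nu=P_p-r$ on $\Sigma$, up to a constant. Together with the mass this determines $\nu$:
$$\nu=\sigma\nu_0+\nu[P_p-r].\tag{4.3}$$

Now consider the impulses
$$m=(m_1,m_2)=\big(\langle\nu,Y\rangle,\langle\nu,\tfrac12|Y|^2\rangle\big),$$
and let $m^0$ be those of $\nu_0$. Let $\mathcal M$ be the symmetric positive definite matrix given by $\mathcal Mp\cdot p=\int_{\mathbb R^2}|\nabla\tilde P_p|^2$, and set $\tilde p=\mathcal M^{-1}(\sigma m^0-m)$. By (4.3),
$$|p-\tilde p|\le C\varepsilon^2M'\le C,\qquad |m|\le C\|\nu\|,\qquad C^{-1}\|\nu\|\le1+|\tilde p|\le C\|\nu\| .\tag{4.4}$$
Estimate (4.2) follows from (4.3) and (4.4).

Lemma 4.1 gives
$$\frac d{dt}\langle\mu,x-h\rangle=\langle\mu,u^e-h'\rangle,\qquad \frac d{dt}\langle\mu,\tfrac12|x-h|^2\rangle=\langle\mu,(x-h)\cdot(u^e-h')\rangle .$$
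On the solid $u^e=u^e(h)+O(\varepsilon M')$. Therefore
$$m'=\varepsilon^{-2}J(m)p+O(M'\|\nu\|),\qquad J(m)p=-\big(p_2m_1^\perp+\sigma p_1^\perp,\ m_1\cdot p_1^\perp\big).$$
The singular term is gyroscopic: $p\cdot J(m)p=0$ for every $p$. Hence, by (4.4),
$$\frac d{dt}\,\frac12\mathcal M\tilde p\cdot\tilde p=-\varepsilon^{-2}\tilde p\cdot J(m)(p-\tilde p)+O(M'|\tilde p|\,\|\nu\|)\le CM'(1+|\tilde p|^2).$$
Gronwall's lemma and (4.4) give (4.1). ∎

## 5 Convergence to the Euler equations: Proof of Theorem 2.2

Let $\delta$ and $\bar\varrho$ be given by Theorem 2.4 with $3A$ in place of $A$. We set
$$D=2\delta^{-2},\qquad M'=2\delta^{-3},\qquad B=2C_0Ae^{C_0M'T}.$$
In this section $C$ depends on $A,M,T,\mathfrak S$, possibly through $\delta$ and $B$. The constant $\eta$ is chosen last, small with respect to all these quantities.

### 5.1 Reduction to point vortices

Consider an interval $[0,T']\subset[0,T]$ on which the solution exists and
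$$|X_i-X_j|\ge\delta\ \ (i\neq j),\qquad\|\mu_i\|\le B .\tag{5.1}$$
Then $|X_i-h_i|\le B\eta$, and $\mu_i$ is supported in $B(X_i,2B\eta)$. Since $\langle\mu_j,x-X_j\rangle=0$, Taylor's formula gives, for $k\le2$ and $|x-X_j|\ge\delta/2$,
$$\big|\nabla^k\big(K*\mu_j-\sigma_jK(\cdot-X_j)\big)(x)\big|\le C\eta^2|x-X_j|^{-3-k}.\tag{5.2}$$
By (5.1), $\sum_{j\ne i}|x-X_j|^{-3}\le C$ in $B(X_i,\delta/2)$, uniformly in $N$. In particular $|\nabla^2u_i^e|\le C$ there. Lemma 4.1 and Taylor's formula yield
$$X_i'=\sigma_i\langle\mu_i,u_i^e\rangle=u_i^e(X_i)+O(\eta^2)=\sum_{j\ne i}\sigma_jK(X_i-X_j)+O(\eta^2).$$
Thus (2.6) holds for $\eta$ small.

In the same way, at $t=0$,
$$\Big|\varrho*u-\sum_j\sigma_j(K*\varrho)(\cdot-X_j)\Big|\le C\eta^2\sum_j(1+|\cdot-X_j|)^{-3}.\tag{5.3}$$
The right-hand side is at most $1$ in $L^\infty$ and at most $CN^{1/2}$ in $L^2$. So the initial hypotheses of Theorem 2.4 hold with $3A$.

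### 5.2 Absence of collision

By Theorem 2.4 (a), $|X_i-X_j|\ge2\delta$ on $[0,T']$. By (b) and (5.2), $|\nabla u_i^e|\le M'$ in $B(X_i,\delta/2)$, which contains $B(h_i,2\varepsilon_i)$. Proposition 4.2 then gives $\|\mu_i\|\le B/2$, and (4.2) bounds the velocities of the solids.

Both inequalities in (5.1) are strict at $t=0$, and both have been improved. By continuity the solution exists on $[0,T]$ and satisfies (5.1) there. This proves (2.2).

### 5.3 Comparison with the limit flow

Let $\mathbb Q$ be the orthogonal projection of $L^2(\mathbb R^2;\mathbb R^2)$ onto gradients. For $p\ge2$ its norm on $L^p$ is at most $Cp$.

Taking the curl, one checks that the field $\bar u$ of Theorem 2.4 solves the Euler equations with the force
$$F=\sum_j\sigma_j\bar\varrho(\cdot-X_j)(\bar u-X_j')^\perp .$$
By (a) and (c), $\|F\|_{L^\infty}\le C$ and $\|F\|_{L^1}\le CN\le C\ell^{-2}$. The difference $d=\bar u-U$ is Lipschitz, with constant at most $2M+1$. Since $U\cdot\nabla d$ and $d\cdot\nabla U$ have the same divergence,
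$$\partial_td+U\cdot\nabla d=F-d\cdot\nabla\bar u-\mathbb Q(F-d\cdot\nabla\bar u-d\cdot\nabla U).$$
Consequently
$$\|d(t)\|_{L^p}\le Ce^{Cp}\big(\|d(0)\|_{L^p}+\ell^{-2/p}\big),\qquad 2\le p<+\infty.$$

By condition 3 and (5.3), and because $K*\bar\varrho-K*\varrho$ is bounded and compactly supported, we have $\|d(0)\|_{L^2}\le C\ell^{-1}$ and $\|d(0)\|_{BMO}\le C$. Comparing the means of $d(0)$ on concentric dyadic discs with radii between $1$ and $\ell^{-1}$, we get $\|d(0)\|_{L^\infty}\le C(1+|\ln\ell|)$. We take $p=2$, and then $p=2+\sqrt{|\ln\ell|}$. As $\|d\|_{L^\infty}\le C(1+\|d\|_{L^p})$, we obtain
$$\|d(t)\|_{L^2}\le C\ell^{-1},\qquad\|d(t)\|_{L^\infty}\le Ce^{C\sqrt{|\ln\ell|}} .\tag{5.4}$$

By (c), $|X_i'-U(X_i)|\le\delta^{-2}+\|d\|_{L^\infty}$. Gronwall's lemma gives (2.4) after undoing (2.5).

Finally $u-\bar u$ is the sum of the fields $K*\mu_j-\sigma_j(K*\bar\varrho)(\cdot-X_j)$. By (4.2) and (5.2), the $j$-th one is bounded by $C/(\varepsilon_j+|x-h_j|)$ in $B(X_j,\delta/2)$, and by $C(1+|x-X_j|)^{-3}$ outside. Hence $\|u-\bar u\|_{L^2}^2\le C\sum_j\ln(1/\varepsilon_j)$. With (5.4), this gives (2.3) after undoing (2.5). ∎

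## 6 Separation of the vortices: Proof of Theorem 2.4

Let $L$ be a large number, to be chosen in terms of $A,M,T$. We set
$$\lambda=L^{1/2},\qquad\kappa=L^{-3/4},\qquad\delta=e^{-L^3},\qquad\bar\varrho=\varrho_L*\varrho_\kappa .$$
In Sections 6 to 8, the constants implied by $\lesssim$ depend on $A,M,T$, **but not on $L$ or $N$**. We write
$$u^\kappa=\sum_j\sigma_j(K*\varrho_\kappa)(\cdot-X_j),\qquad n(x,r)=\#\{j:|X_j-x|\le r\},$$
so that $\bar u=\varrho_L*u^\kappa$.

### 6.1 Modulation of the Euler flow

Near a given point, the vortices may drift collectively with respect to $U$. We remove this drift by using the invariance of the Euler equations under time-dependent translations.

For $\alpha\in\mathbb R^2$, let $a^\alpha(t)$ and $b^\alpha(t)$ be the trajectories of $\bar u$ and of $\varrho_L*U$ starting from $\alpha$. Set
$$\xi^\alpha=a^\alpha-b^\alpha,\qquad U^\alpha(t,x)=U(t,x-\xi^\alpha(t))+(\xi^\alpha)'(t),\qquad v^\alpha=u^\kappa-U^\alpha .$$
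The bounded vorticity $\operatorname{curl}U^\alpha$ is transported by $U^\alpha$, and by construction
$$(\varrho_L*v^\alpha)(t,a^\alpha(t))=0 .\tag{6.1}$$
At each time the map $\alpha\mapsto a^\alpha(t)$ is onto. We define
$$y^\alpha=(L^2+|x-a^\alpha|^2)^{1/2},\qquad\mathcal E^\alpha=\int_{\mathbb R^2}(L/y^\alpha)^3|v^\alpha|^2dx .$$
The fields $v^\alpha$ are bounded and Lipschitz in $(t,x)$, and the $a^\alpha$ are Lipschitz, uniformly in $\alpha$, with bounds which may depend on $N$. So $\sup_\alpha\mathcal E^\alpha$ is continuous in time.

At $t=0$, $v^\alpha$ is equal to $u^\kappa-U$ minus its $\varrho_L$-mean around $\alpha$. The field $u^\kappa-U$ differs from the one in (2.7) by a sum of terms supported in the discs $B(X_j,1)$. These discs have bounded overlap, and each term has squared $L^2$ norm $\lesssim\ln L$. The John–Nirenberg inequality therefore gives
$$\mathcal E^\alpha(0)\lesssim L^2\ln L .\tag{6.2}$$

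Let $[0,T^*]\subset[0,T']$ be the largest interval on which
$$\sup_\alpha\mathcal E^\alpha\le L^{9/4},\qquad|X_i-X_j|\ge\delta\ \ (i\ne j),\qquad|X_i-X_j|\ge100L\ \ (\sigma_i\ne\sigma_j).\tag{6.3}$$
These inequalities are strict at $t=0$. From now on we work on $[0,T^*]$, and we omit the index $\alpha$ when it is fixed.

**Lemma 6.1.** *One has $\|\nabla\bar u\|_{L^\infty}\le M+1$ and, for all $\alpha$ and $x$,*
$$n(x,5\kappa)\lesssim\|v\|_{L^2(B(x,10\kappa))},\qquad n(x,10\lambda)\lesssim L^{9/8},\qquad n(x,3L)\lesssim L^2,\tag{6.4}$$
$$|U^\alpha(x)-a'|+|\varrho_\lambda*u^\kappa(x)-a'|\lesssim y(x),\tag{6.5}$$
$$|v(x)|\lesssim L^{-7/8}y(x)+L^{5/8}+\sum_{|X_j-x|\le2\lambda}\frac1{\kappa+|x-X_j|}.\tag{6.6}$$

*Proof.* By (6.3),
$$\big|\nabla\bar u(a^\alpha)-\nabla(\varrho_L*U)(b^\alpha)\big|=|\nabla(\varrho_L*v^\alpha)(a^\alpha)|\lesssim L^{-7/8}.$$
This gives the bound on $\nabla\bar u$. Comparing the linearized equations for $a^\alpha$ and $b^\alpha$, we also get $|\nabla_\alpha\xi|+|\nabla_\alpha\xi'|\lesssim L^{-7/8}$. Since the flow of $\bar u$ is bi-Lipschitz,
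$$\|v^\alpha-v^\beta\|_{L^\infty}\lesssim L^{-7/8}|a^\alpha-a^\beta| .\tag{6.7}$$

Let $5\kappa\le r\le3L$. We test $\operatorname{curl}v$ with a cutoff function equal to $1$ on $B(x,6r/5)$ and supported in $B(x,2r)$. All the vortices involved have the same sign, so
$$n(x,r)\lesssim r^2+\|v\|_{L^2(B(x,2r))}.$$
For $r=5\kappa$ the term $r^2$ can be dropped, because $n(x,r)$ is an integer and $\kappa$ is small. For the other two radii we use the frame $\beta$ such that $a^\beta=x$. This proves (6.4).

Next, $U^\alpha(x)-a'=U(x-\xi)-(\varrho_L*U)(a-\xi)=O(y)$. With the same $\beta$ as above, $|\varrho_\lambda*v^\beta(x)|\lesssim L^{9/8}/\lambda=L^{5/8}$. Thus $\varrho_\lambda*u^\kappa(x)=\bar u(x)+O(L)$. Since $a'=\bar u(a)$, (6.5) follows.

Finally $v^\beta-\varrho_\lambda*v^\beta=(K-K*\varrho_\lambda)*\operatorname{curl}v^\beta$. This kernel is supported in $B(0,\lambda)$ and bounded by $C/|x|$. Together with (6.7), this gives (6.6). ∎

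### 6.2 Local energy

The following two propositions are proved in Sections 7 and 8. They hold for each $\alpha$, with constants independent of $\alpha$.

**Proposition 6.2.** *There is a Lipschitz function $w$ on $[0,T^*]\times\mathbb R^2$ such that:*

*(i) $w$ is comparable to $(L/y)^3$, $|\nabla w|\lesssim w/y$, and $|\partial_tw+U^\alpha\cdot\nabla w|\lesssim w$;*

*(ii) on each disc $B(X_j,2\kappa)$, $w$ takes a constant value $w_j(t)$, and $|w_j'|\lesssim w_j$;*

*(iii) $|v|\lesssim L^{-1/5}y$ almost everywhere on $\{\nabla w\ne0\}$.*

Let $G_\kappa=G-G*\varrho_\kappa*\varrho_\kappa$. By Newton's theorem, $G_\kappa$ is nonnegative and vanishes for $|x|\ge2\kappa$. Moreover
$$|\nabla G_\kappa(x)|\lesssim|x|^{-1},\qquad G_\kappa(x)\ge\frac1{2\pi}\ln\frac\kappa{|x|}-C .\tag{6.8}$$

**Proposition 6.3.** *The local energy*
$$E=\frac12\int_{\mathbb R^2}w|v|^2dx+\sum_{i<j}w_i\,G_\kappa(X_i-X_j)$$
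*satisfies $E'\lesssim E$ almost everywhere on $[0,T^*]$.*

### 6.3 Conclusion

At $t=0$ the sum in $E$ vanishes, since $2\kappa<1/A$. By (6.2) and Gronwall's lemma, $E\lesssim L^2\ln L$ on $[0,T^*]$, for every $\alpha$. Hence $\sup_\alpha\mathcal E^\alpha\le\frac12L^{9/4}$ for $L$ large.

Given $t$ and $i\neq j$, choose $\alpha$ with $a^\alpha(t)=X_i(t)$. Then $w_i=w_j\gtrsim1$ if $|X_i-X_j|<2\kappa$, so that $G_\kappa(X_i-X_j)\lesssim L^2\ln L$. By (6.8), $|X_i-X_j|\ge2\delta$ for $L$ large.

Now let $|x-X_i|\le\delta/2$. Only the vortices within distance $3L$ of $x$ contribute to the difference $\sum_{j\ne i}\sigma_jK(x-X_j)-\bar u(x)$. By (6.4), this difference is $O(L^2/\delta)$ and its gradient is $O(L^2/\delta^2)$. This proves (b) and (c) on $[0,T^*]$. It also gives
$$\frac d{dt}|X_i-X_j|\ge-(M+1)|X_i-X_j|-CL^2/\delta .$$
Two vortices of opposite signs start at distance at least $\delta^{-2}$, so they stay at distance at least $200L$ when $L$ is large.

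All the inequalities in (6.3) have been improved. Hence $T^*=T'$, and Theorem 2.4 is proved. ∎

## 7 Construction of the weight: Proof of Proposition 6.2

We will replace $y$ by a nearby function $z$ which is flat on clusters, and take $w=(L/z)^3$. Note that $y\geq L$, $|\nabla y|\le1$ and $|\nabla^2y|\lesssim1/L$.

Let $\chi$ be a smooth even function with values in $[0,1]$, equal to $1$ on $B(0,2\lambda)$ and supported in $B(0,3\lambda)$, with $|\nabla^k\chi|\lesssim\lambda^{-k}$ for $k\le2$. Let $\bar n$ be the supremum of $n(x,10\lambda)$ over $t$ and $x$. By (6.4), $\kappa\bar n/\lambda\lesssim L^{-1/8}$. So for $L$ large,
$$4\kappa\bar n\|\nabla\chi\|_{L^\infty}\le1,\qquad4\kappa\bar n\le\lambda,\qquad\bar n/\lambda\le L .\tag{7.1}$$

### 7.1 First step. Two minimization problems

Put $y_i=y(X_i)$. Let $(z_1,\dots,z_N)$ be the unique minimizer of
$$\frac12\sum_i(z_i-y_i)^2+4\kappa\sum_{i<j}\chi(X_i-X_j)|z_i-z_j| .$$
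Then let $z(x)$ be the unique minimizer of
$$s\mapsto\frac12(s-y(x))^2+4\kappa\sum_j\chi(x-X_j)|s-z_j| .$$
Denote by $\operatorname{Sgn}$ the subdifferential of the absolute value. The minimizers are characterized by
$$y_i-z_i=4\kappa\sum_j\chi(X_i-X_j)s_{ij},\qquad s_{ij}=-s_{ji}\in\operatorname{Sgn}(z_i-z_j),\tag{7.2}$$
$$y(x)-z(x)=4\kappa\sum_j\chi(x-X_j)s_j(x),\qquad s_j(x)\in\operatorname{Sgn}(z(x)-z_j).\tag{7.3}$$

By (7.1), $|z-y|\le\lambda$, so $z$ and $y$ are comparable. Subtract (7.3) at two nearby points and use that $\operatorname{Sgn}$ is monotone. This gives
$$|z(x)-z(x')|\le|y(x)-y(x')|+4\kappa\sum_j|\chi(x-X_j)-\chi(x'-X_j)|,$$
whence $|\nabla z|\le2$. The same monotonicity argument applied to (7.2) shows that the $z_i$ are Lipschitz in time. The value $z(x)$ is nondecreasing in $y(x)$ and in each $z_j$, and it commutes with the addition of a common constant to them. So $z$ is Lipschitz in time as well. These two time bounds may depend on $N$; they only serve to justify the computations below.

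If $|x-X_i|\le2\kappa$, then by (7.1) and (7.2),
$$\Big|y(x)-z_i-4\kappa\sum_{j\ne i}\chi(x-X_j)s_{ij}\Big|\le2|x-X_i|\le4\kappa .$$
As $\chi(x-X_i)=1$, the value $z_i$ solves (7.3), with $s_j(x)=s_{ij}$ for $j\neq i$ and a suitable $s_i(x)\in[-1,1]$. Therefore
$$z=z_i\quad\text{on }B(X_i,2\kappa).\tag{7.4}$$

### 7.2 Second step. A counting bound

**Lemma 7.1.** *For all $x$ and $0<r\le2\lambda$,*
$$\#\{j:\ |X_j-x|\le r,\ z_j\ne z(x)\}\le r/\kappa .$$

*Proof.* Let $I$ be the set of those $j$ with $|X_j-x|\le r$ and $z_j>z(x)$. For $j\in I$, subtract (7.3) from (7.2). Replacing $\chi(X_j-X_l)$ by $\chi(x-X_l)$ costs at most $r$, by (7.1). Hence
$$2r\ge z_j-z(x)+4\kappa\sum_l\chi(x-X_l)\big(s_{jl}-s_l(x)\big).$$
Every term of the sum is nonnegative, since $z_j-z_l>z(x)-z_l$. For $l\in I$ we have $\chi(x-X_l)=1$ and $s_l(x)=-1$. So $2r\ge4\kappa\sum_{l\in I}(s_{jl}+1)$.

Summing over $j\in I$ and using the antisymmetry of $s_{jl}$, we obtain $2r|I|\ge4\kappa|I|^2$. Thus $|I|\le r/(2\kappa)$. The indices with $z_j<z(x)$ are treated in the same way. ∎

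In particular no such vortex lies at distance less than $\kappa$ from $x$, and a dyadic summation gives
$$\sum_{|X_j-x|\le2\lambda,\ z_j\ne z(x)}\frac1{|x-X_j|}\lesssim\frac{\ln L}\kappa\lesssim L^{4/5}.\tag{7.5}$$

### 7.3 Third step. Time derivatives

We call *cluster* a maximal set of indices on which $z_i$ is constant.

**Lemma 7.2.** *For every cluster $\mathcal C$ and every $\varphi\in C^2(\mathbb R^2)$,*
$$\Big|\sum_{i\in\mathcal C}(X_i'-a')\cdot\nabla\varphi(X_i)\Big|\lesssim\sum_{i\in\mathcal C}\Big(y_i|\nabla\varphi(X_i)|+\bar n\sup_{B(X_i,2\lambda)}|\nabla^2\varphi|\Big).$$

*Proof.* The kernel $K^\flat=K-K*\varrho_\kappa*\varrho_\lambda$ is odd, supported in $B(0,2\lambda)$ and bounded by $C/|x|$. By (2.6),
$$X_i'-a'=\big(\varrho_\lambda*u^\kappa(X_i)-a'\big)+e_i+\sum_{j\ne i}\sigma_jK^\flat(X_i-X_j).$$
By (6.5) and (7.5), everything on the right is $O(y_i)$, except the terms with $j\in\mathcal C$. Vortices within distance $2\lambda$ have the same sign. So the remaining terms contribute
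$$\frac12\sum_{i\ne j\in\mathcal C}\sigma_jK^\flat(X_i-X_j)\cdot\big(\nabla\varphi(X_i)-\nabla\varphi(X_j)\big),$$
which is bounded as claimed. ∎

We apply the lemma with $\varphi=\chi(\cdot-x)$. By (7.1), for every $x$ and every cluster $\mathcal C$,
$$\Big|\sum_{i\in\mathcal C}(X_i'-a')\cdot\nabla\chi(X_i-x)\Big|\lesssim\frac{y(x)}\lambda\,\#\{i\in\mathcal C:|X_i-x|\le5\lambda\}.\tag{7.6}$$

Summing (7.2) over a cluster $\mathcal C$, with common value $z_{\mathcal C}$, we get
$$|\mathcal C|\,z_{\mathcal C}=\sum_{i\in\mathcal C}y_i-4\kappa\sum_{i\in\mathcal C,\,j\notin\mathcal C}\chi(X_i-X_j)s_{ij}.\tag{7.7}$$
There are finitely many possible orderings of the $z_i$, ties included. On the set of times where a given ordering occurs, the clusters and the signs in (7.7) are fixed. Lipschitz functions which agree on a set have the same derivative almost everywhere on that set. Hence, for almost every $t$, all the $z_i$ with $i\in\mathcal C$ have the same derivative $z_{\mathcal C}'$, and
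$$|\mathcal C|\,z_{\mathcal C}'=\sum_{i\in\mathcal C}(X_i'-a')\cdot\nabla y(X_i)-4\kappa\sum_{i\in\mathcal C,\,j\notin\mathcal C}s_{ij}\nabla\chi(X_i-X_j)\cdot\big((X_i'-a')-(X_j'-a')\big).$$

By Lemma 7.2 the first sum is $O(|\mathcal C|z_{\mathcal C})$. In the second one, $s_{ij}$ depends only on the clusters of $i$ and $j$. For the terms in $X_i'-a'$, we fix $j$ and apply (7.6) to $\mathcal C$. For the terms in $X_j'-a'$, we fix $i$ and apply (7.6) to each of the other clusters. In both cases the total is $\lesssim|\mathcal C|z_{\mathcal C}\,\kappa\bar n/\lambda$. Thus
$$|z_i'|\lesssim z_i\quad\text{for all }i.\tag{7.8}$$

### 7.4 Fourth step. Conclusion

Almost everywhere on the set $\{z(t,x)=z_j(t)\}$, we have $\nabla z=0$ and $\partial_tz=z_j'$. The complement $\mathcal O$ of the union of these sets is open. In $\mathcal O$ the signs $s_j(x)$ are locally constant, and they depend only on the cluster of $j$. Since $(\partial_t+a'\cdot\nabla)y=0$, differentiating (7.3) gives in $\mathcal O$
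$$(\partial_t+a'\cdot\nabla)z=4\kappa\sum_js_j(x)\nabla\chi(x-X_j)\cdot(X_j'-a')=O(y),$$
by (7.6). With (7.8) and (6.5), we conclude that $|\partial_tz+U^\alpha\cdot\nabla z|\lesssim z$ almost everywhere.

Now set $w=(L/z)^3$. Property (i) has just been proved, and (ii) follows from (7.4) and (7.8). In $\mathcal O$, (6.6) and (7.5) give $|v|\lesssim L^{-7/8}y+L^{4/5}\lesssim L^{-1/5}y$. This is (iii). ∎

## 8 Local energy estimate: Proof of Proposition 6.3

We write $\tilde U=U^\alpha$, $\tilde\omega=\operatorname{curl}\tilde U$, $\varrho^j=\varrho_\kappa(\cdot-X_j)$ and $\langle F\rangle_j=\int\varrho^jF$. We also set
$$\Theta(x)=|v(x)|^2+\kappa^{-2}\int_{B(x,10\kappa)}|v|^2 .$$
By (6.3), (6.4) and (6.6),
$$\kappa^{-2}n(x,5\kappa)^2\lesssim\Theta(x)\lesssim L^2y(x)^2,\qquad\int w\Theta\lesssim\mathcal E\lesssim\min(E,L^{9/4}).\tag{8.1}$$

### 8.1 Equation for the error

Vortices within distance $2\kappa$ have the same sign. So (2.6) can be written as
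$$X_j'=\langle\tilde U\rangle_j+\langle v\rangle_j+\zeta_j+e_j,\qquad\text{where}\quad\sigma_j\zeta_j^\perp=\sum_{i\ne j}\nabla G_\kappa(X_j-X_i).\tag{8.2}$$
We introduce the force
$$f=\Big(\sum_j\sigma_j\varrho^j(X_j'-\tilde U)-\tilde\omega v\Big)^\perp .$$
Then $\partial_t\operatorname{curl}v=-\operatorname{div}\big((\operatorname{curl}v)\tilde U+\tilde\omega v\big)-\operatorname{curl}f$. The fields $\partial_tv+\xi''$, $\tilde U\cdot\nabla v$, $v\cdot\nabla\tilde U$ and $f$ belong to $L^2$, and the second and third have the same divergence. It follows that
$$\partial_tv+\tilde U\cdot\nabla v+v\cdot\nabla\tilde U+f+\nabla q=0,\qquad\nabla q=\xi''-\mathbb Q(2v\cdot\nabla\tilde U+f).\tag{8.3}$$
By (8.2),
$$f=(\operatorname{curl}v)v^\perp+\sum_j\sigma_j\varrho^j(\langle v\rangle_j-v)^\perp+\sum_j\sigma_j\varrho^j\zeta_j^\perp+g,\tag{8.4}$$
where $g=\sum_j\sigma_j\varrho^j(e_j+\langle\tilde U\rangle_j-\tilde U)^\perp$. Since $\delta\le\kappa$, we have $|g(x)|\lesssim\kappa^{-1}n(x,\kappa)\lesssim\Theta(x)^{1/2}$.

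**Lemma 8.1.** *For every vector field $Z\in L^2\cap W^{1,1}_{loc}$,*
$$\Big|\int f\cdot Z\Big|\lesssim\int\big(\Theta|\nabla Z|+\Theta^{1/2}|Z|\big).$$

*Proof.* The first term in (8.4) is $\operatorname{div}(v\otimes v)-\frac12\nabla|v|^2$, and we integrate it by parts. The last term has just been bounded.

For the second term, let $B_j=B(X_j,\kappa)$. The Sobolev–Poincaré inequality gives
$$\Big|\int\varrho^j(\langle v\rangle_j-v)^\perp\cdot Z\Big|=\Big|\int\varrho^jv^\perp\cdot(Z-\langle Z\rangle_j)\Big|\lesssim\kappa^{-2}\|v\|_{L^2(B_j)}\int_{B_j}|\nabla Z| .$$
We sum over $j$ and use the first bound in (6.4).

The third term contributes $\sum_{i<j}\nabla G_\kappa(X_i-X_j)\cdot(\langle Z\rangle_i-\langle Z\rangle_j)$. Only pairs with $|X_i-X_j|\le2\kappa$ appear. By (6.8), each of them is $\lesssim\kappa^{-2}\int_{B(X_i,3\kappa)}|\nabla Z|$. We conclude by (8.1). ∎

### 8.2 The energy identity

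The weight is constant on the support of each $\varrho^j$. Therefore, by (8.2) and the definition of $f$,
$$\int wv\cdot f=\sum_j\sigma_jw_j\langle v\rangle_j\cdot\zeta_j^\perp+\int wv\cdot g .$$
Moreover $w_i=w_j$ whenever $|X_i-X_j|<2\kappa$. So the derivative of the sum in $E$ is
$$\sum_{i<j}w_i'\,G_\kappa(X_i-X_j)+\sum_j\sigma_jw_j\big(\langle\tilde U\rangle_j+\langle v\rangle_j+e_j\big)\cdot\zeta_j^\perp .$$
We multiply (8.3) by $wv$, integrate, and add this derivative. The singular terms $\langle v\rangle_j\cdot\zeta_j^\perp$ cancel, and we are left with
$$
\begin{aligned}
E'={}&\frac12\int(\partial_tw+\tilde U\cdot\nabla w)|v|^2-\int wv\cdot(v\cdot\nabla\tilde U+g)+\sum_{i<j}w_i'\,G_\kappa(X_i-X_j)\\
&+\sum_{i<j}w_i\big(\langle\tilde U\rangle_i-\langle\tilde U\rangle_j+e_i-e_j\big)\cdot\nabla G_\kappa(X_i-X_j)-\int wv\cdot\nabla q .
\end{aligned}
$$
The first line is $\lesssim E$, by Proposition 6.2 and (8.1). Since $|e_i|\le\delta\le|X_i-X_j|$, the sum in the second line is
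$$\lesssim\sum_iw_i\,n(X_i,2\kappa)\lesssim\kappa^{-2}\int w\,n(x,5\kappa)^2dx\lesssim E .$$
It remains to prove that
$$\Big|\int wv\cdot\nabla q\Big|\lesssim\mathcal E .\tag{8.5}$$

### 8.3 Estimate of the pressure term

We decompose
$$wv=\phi+m\,\varrho_L(\cdot-a),\qquad m=\int wv .$$
Then
$$\int\phi=0,\qquad|m|\lesssim L\mathcal E^{1/2},\qquad\int|\phi|^2/w\lesssim\mathcal E .$$

*The mean part.* We differentiate (6.1) in time and use (8.3). With $\varrho_L$ centered at $a$, this gives
$$\int\varrho_L\nabla q=\int\big((\tilde U-a')\cdot\nabla\varrho_L\big)v-\int\varrho_L\,(v\cdot\nabla\tilde U+f).$$
By (6.5), Lemma 8.1 and (8.1), the right-hand side is $\lesssim\mathcal E^{1/2}/L+\mathcal E/L^3\lesssim\mathcal E^{1/2}/L$. Its product with $m$ is $\lesssim\mathcal E$.

*The part with zero mean.* Let $Z=\mathbb Q\phi$. By (8.3) and Lemma 8.1,
$$\Big|\int\phi\cdot\nabla q\Big|\lesssim\int\Theta^{1/2}|Z|+\int\Theta|\nabla Z| .\tag{8.6}$$
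Let $R_k=2^kL$, $A_0=B(a,L)$, and $A_k=B(a,R_k)\setminus B(a,R_{k-1})$ for $k\ge1$. Let $\tilde A_k$ be the union of $A_k$ and its neighbours. On $\tilde A_k$, $y$ is comparable to $R_k$ and $w$ to $8^{-k}$.

Away from the origin, $\mathbb Q$ has a smooth kernel $\mathcal K$, homogeneous of degree $-2$. Since $\int\phi=0$, for $k\ge2$ and $x\in A_k$ we have
$$
\begin{aligned}
Z(x)={}&\mathbb Q(\phi1_{\tilde A_k})(x)+\sum_{l\le k-2}\int_{A_l}\big(\mathcal K(x-x')-\mathcal K(x-a)\big)\phi(x')\,dx'\\
&-\mathcal K(x-a)\sum_{l\ge k-1}\int_{A_l}\phi+\sum_{l\ge k+2}\int_{A_l}\mathcal K(x-x')\phi(x')\,dx' .
\end{aligned}
$$
Hence
$$\|Z\|_{L^2(A_k)}\lesssim\sum_{l\le k}4^{l-k}\|\phi\|_{L^2(A_l)}+\sum_{l>k}2^{l-k}\|\phi\|_{L^2(A_l)} .$$
For $k\le1$ this follows directly from $\|Z\|_{L^2}\le\|\phi\|_{L^2}$. With the weights $8^{k/2}$, the coefficients become $2^{-|k-l|/2}$. Young's inequality for series then gives
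$$\int|Z|^2/w\lesssim\int|\phi|^2/w\lesssim\mathcal E .\tag{8.7}$$
So the first integral in (8.6) is $\lesssim\mathcal E$.

For the second integral, note that $\operatorname{curl}Z=0$ and $\operatorname{div}Z=v\cdot\nabla w-m\cdot\nabla\varrho_L(\cdot-a)$. On $\tilde A_k$ we write
$$Z=Z_1+Z_2,\qquad Z_1=-\nabla G*(1_{\tilde A_k}\,v\cdot\nabla w).$$
We have $\|Z_1\|_{L^2(\tilde A_k)}\lesssim R_k\|v\cdot\nabla w\|_{L^2(\tilde A_k)}\lesssim(8^{-k}\mathcal E)^{1/2}$. By (8.7) the same bound holds for $Z_2$. The divergence of $Z_2$ in $\tilde A_k$ is $-m\cdot\nabla\varrho_L(\cdot-a)$, which vanishes there if $k\ge2$. Interior elliptic estimates give, on $A_k$,
$$|\nabla Z_2|\lesssim R_k^{-2}(8^{-k}\mathcal E)^{1/2}+1_{k\le1}|m|L^{-3}\lesssim8^{-k}\,\mathcal E^{1/2}L^{-2}\lesssim8^{-k}.\tag{8.8}$$

The term $Z_1$ is where Proposition 6.2 (iii) is needed. Let $H_k=\int_{\tilde A_k}\Theta$. The Calderón–Zygmund inequality and interpolation give
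$$\|\nabla Z_1\|_{L^{12}}\lesssim\|v\cdot\nabla w\|_{L^{12}(\tilde A_k)}\lesssim\frac{8^{-k}}{R_k}\,(L^{-1/5}R_k)^{5/6}H_k^{1/12}.$$
On the other hand, by (8.1),
$$\|\Theta\|_{L^{12/11}(A_k)}\lesssim(LR_k)^{1/6}H_k^{11/12}.$$
The powers of $L$ and $R_k$ cancel in the product. Together with (8.8), this gives $\int_{A_k}\Theta|\nabla Z|\lesssim8^{-k}H_k$. Summing over $k$ and using (8.1), we see that the second integral in (8.6) is $\lesssim\mathcal E$.

This proves (8.5), and with it Proposition 6.3. ∎

## 9 Construction of admissible data: Proof of Proposition 2.3

In this section $\omega$ and $U$ are taken at $t=0$, and the constants $C$ depend only on $\omega$ and $\mathfrak S$.

### 9.1 First step. Separation of the signs

If $\omega$ has one sign, let $f^\pm=\omega^\pm$. Otherwise $\omega$ is Lipschitz. In that case we remove from $\omega^\pm$ its part lying within distance $(D+2)\ell$ of $\{\omega^\mp>0\}$. The removed part is $O(D\ell)$, and it lives on a set whose measure tends to $0$ with $\ell$. We multiply what remains by a factor $1+o(\ell)$, so as to obtain functions $f^\pm$ with
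$$\int f^\pm=\ell^2\Big\lceil\ell^{-2}\int\omega^\pm\Big\rceil .$$
Since $\int\omega\in\ell^2\mathbb Z$, the function $\omega-f^++f^-$ has zero integral. It is supported in a fixed disc and is $o(\ell)$ in $L^4$. Its velocity field is therefore $o(\ell)$ in $L^2\cap L^\infty$.

From now on we use the units (2.5).

### 9.2 Second step. Positions

We use a dyadic rounding, as in the study of uniformly spread sets [16]. Let $f=f^+$ or $f^-$. Choose $c_1\in(0,\frac12]$, independent of $\ell$ and $D$, with $c_1^2\|f\|_{L^\infty}\le1$. Cover the support of $f$ by a square of side $2^Jc_1\le C/\ell$, and cut it dyadically into cells of side $c_1$. Order the cells so that every dyadic square is a run of consecutive cells.

Let $S_q$ be the mass of $f$ in the first $q$ cells. Then $n_q=\lfloor S_q\rfloor-\lfloor S_{q-1}\rfloor$ is $0$ or $1$. When $n_q=1$, we put one center $h_i$ anywhere in the middle third of the $q$-th cell, with the sign attached to $f$. Condition 1 and the claim on $N$ follow.

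Let $\mathsf d$ be equal to $n_qc_1^{-2}-f$ on the $q$-th cell. Its integral is less than $1$ in absolute value on every dyadic square, and it vanishes on the largest one. Let $\mathsf d_k$ be the function obtained by averaging $\mathsf d$ on the squares of side $2^kc_1$. Then $\mathsf d_k-\mathsf d_{k+1}$ is $O(4^{-k})$ and has zero mean on each square of side $2^{k+1}c_1$. So it is the divergence of a field of size $O(2^{-k})$, with zero normal trace on these squares. The term $\mathsf d-\mathsf d_0$ is treated likewise. Hence $\mathsf d=\operatorname{div}F$, with $|F|\le C$ and $F$ supported in a square of side $C/\ell$.

Now let $\mu_i$ be any measures with mass $\sigma_i$ and $\|\mu_i\|\le2$, supported in $B(h_i,1)$. Replacing each occupied cell by $\varrho*\mu_i$ changes $F$ by a bounded amount, within a bounded distance of the cell. The operator $F\mapsto K*\operatorname{div}F$ is bounded on $L^2$ and from $L^\infty$ to $BMO$. Thus $u=\sum_iK*\mu_i$ satisfies condition 3, with $A$ independent of $D$ and $\ell$.

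### 9.3 Third step. Velocities

Apply the last conclusion with $\mu_i=\sigma_i\delta_{h_i}$. Since $U$ is Lipschitz, the $BMO$ bound shows that $\sum_j\sigma_j\nabla(K*\varrho*\varrho)(\cdot-h_j)$ is bounded. As the centers are separated,
$$\Big|\sum_{j\ne i}\sigma_j\nabla K(x-h_j)\Big|\le C\quad\text{for }|x-h_i|\le c_1/4 .\tag{9.1}$$

Let the shapes, orientations and sizes $\varepsilon_i\le\eta_0$ be given. We look for measures $\mu_i$ which satisfy (4.3) with $p=0$, that is
$$\nu_i=\sigma_i\nu_{0,i}-\nu[r_i],$$
where $r_i$ is computed from $u_i^e=\sum_{j\neq i}K*\mu_j$ as in Section 4.2. This is an affine fixed point problem among measures with masses $\sigma_i$.

A measure of zero mass and unit variation on $\mathcal S_j$ creates a velocity gradient $O(\eta_0|x-h_j|^{-3})$ near the other solids. So the map is a contraction for the norm $\max_i\|\cdot\|$, with ratio $O(\eta_0^3)$. By (9.1), it moves the family $(\sigma_i\nu_{0,i})_i$ by $O(\eta_0^2)$. For $\eta_0$ small there is thus a fixed point with $\|\mu_i\|\le2$.

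The field $u=\sum_iK*\mu_i$ is then constant on each solid, equal to $u_i^e(h_i)$. It is the initial velocity of (2.1) for $h_i'=u_i^e(h_i)$ and $\theta_i'=0$. Conditions 2 and 3 hold, which concludes the proof. ∎

## References

1. S. Armstrong, S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, *Ann. Probab.* 49 (2021).
2. J.-Y. Chemin, *Perfect Incompressible Fluids*, Oxford University Press, 1998.
3. J.-M. Delort, Existence de nappes de tourbillon en dimension deux, *J. Amer. Math. Soc.* 4 (1991).
4. M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, *SIAM J. Math. Anal.* 48 (2016).
5. J. Fritz, R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, *Comm. Math. Phys.* 57 (1977).
6. Th. Gallay, Interaction of vortices in weakly viscous planar flows, *Arch. Ration. Mech. Anal.* 200 (2011).
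7. O. Glass, C. Lacave, A. Munnier, F. Sueur, Dynamics of rigid bodies in a two dimensional incompressible perfect fluid, arXiv:1902.07082.
8. O. Glass, C. Lacave, F. Sueur, On the motion of a small body immersed in a two-dimensional incompressible perfect fluid, *Bull. Soc. Math. France* 142 (2014).
9. O. Glass, C. Lacave, F. Sueur, On the motion of a small light body immersed in a two dimensional incompressible perfect fluid with vorticity, *Comm. Math. Phys.* 341 (2016).
10. O. Glass, A. Munnier, F. Sueur, Point vortex dynamics as zero-radius limit of the motion of a rigid body in an irrotational fluid, *Invent. Math.* 214 (2018); arXiv:1402.5387.
11. O. Glass, F. Sueur, Dynamics of several rigid bodies in a two-dimensional ideal fluid and convergence to vortex systems, arXiv:1910.03158.
12. J. Goodman, T. Y. Hou, J. Lowengrub, Convergence of the point vortex method for the 2-D Euler equations, *Comm. Pure Appl. Math.* 43 (1990).
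13. M. Hauray, Wasserstein distances for vortices approximation of Euler-type equations, *Math. Models Methods Appl. Sci.* 19 (2009).
14. T. D. Hocking, A. Joulin, F. Bach, J.-P. Vert, Clusterpath: an algorithm for clustering using convex fusion penalties, *Proceedings of ICML*, 2011.
15. J. Houot, A. Munnier, On the motion and collisions of rigid bodies in an ideal fluid, *Asymptot. Anal.* 56 (2008).
16. M. Laczkovich, Uniformly spread discrete sets in $\mathbb R^d$, *J. London Math. Soc.* 46 (1992).
17. H. Lamb, *Hydrodynamics*, 6th edition, Cambridge University Press, 1932.
18. C. Marchioro, M. Pulvirenti, *Mathematical Theory of Incompressible Nonviscous Fluids*, Springer, 1994.
19. M. Ménard, Mean-field limit derivation of a monokinetic spray model with gyroscopic effects, arXiv:2204.02145.
20. A. Moussa, F. Sueur, A 2d spray model with gyroscopic effects, arXiv:1112.3514.
21. Q. H. Nguyen, S. Serfaty, Singular mean-field limits via a multiscale mollification metric, arXiv:2607.10686.
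22. M. Rosenzweig, Mean-field convergence of point vortices without regularity, arXiv:2004.04140.
23. M. Rosenzweig, Commutators, mean-field, and supercritical mean-field limits for Coulomb/Riesz gases, arXiv:2603.02169.
24. S. Schochet, The point-vortex method for periodic weak solutions of the 2-D Euler equations, *Comm. Pure Appl. Math.* 49 (1996).
25. S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, *Duke Math. J.* 169 (2020).
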